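\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\def\C{\mathbb C}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\k{\Bbbk}
\def\ii{\mathrm i}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\sS{\mathsf S}
\def\bA{\mathbf A}
\def\hG{\widehat\Gamma}
\def\ev{\mathrm{ev}}
\def\dto{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ExDiv}{ExDiv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
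\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Motivic invariants of Cremona transformations]{Motivic invariants of Cremona transformations in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Lin and Shinder on Cremona transformations of $\P^3$ over every field of characteristic zero: the factorization centers cancel, except for pairs of derived equivalent curves of genus one. For $\P^4_\C$ we prove their conjecture at the level of topological K-theory, and in full for ruled, K3 and abelian centers. The proofs use canonical decompositions of the K-theory lattice, obtained from the monodromy of quantum cohomology.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\phi\colon X_1\dto X_2$ be a birational map over a field $\k$. Its motivic invariant \cite{BirMot,LSZ}
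\[
c(\phi)=\sum_{E\in\ExDiv(\phi^{-1})}[E]\ -\sum_{D\in\ExDiv(\phi)}[D]
\]
counts exceptional divisors in the free abelian group on birational classes, and is additive under composition. In characteristic zero it records the centers of any weak factorization of $\phi$, with signs. Lin and Shinder conjectured that for $\P^3_\k$ and $\P^4_\C$ the centers of a birational automorphism cancel up to derived equivalence, or D-equivalence \cite[Conjectures 1.6 and 1.5]{LS}. We prove the first conjecture in characteristic zero, and a K-theoretic form of the second.

\subsection{Threefolds and atomic decompositions}

\begin{theorem}[= Theorem \ref{thm:three}]\label{intro:three}
Let $\k$ be a field of characteristic zero. For every $\phi\in\Bir(\P^3_\k)$ we have
\[
c(\phi)=\sum_i\,[\P^1]\cdot([C_i]-[C_i']),
\]
where $C_i$ is a smooth projective curve of genus one over a finite extension of $\k$, and $C_i'=\Pic^{a_i}(C_i)$ with $a_i$ prime to the index of $C_i$. In particular $C_i$ and $C_i'$ are D-equivalent.
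\end{theorem}

The invariant vanishes on birational automorphisms of surfaces over perfect fields \cite{LSZ}, and of threefolds over algebraically closed fields of characteristic zero \cite[Theorem 1.1]{LS}. Over nonclosed fields, curves of genus one do contribute \cite[\S3]{BirMot}. Centers of genus at least two cancel by the Torelli theorem \cite[Proposition 2.6]{BirMot}, and those of genus one are governed by torsors under the intermediate Jacobian \cite{HT,BW}.

The main difficulty lies with closed points and conics, which the intermediate Jacobian does not see. The N\'eron--Severi group detects only the permutation representation on their geometric components, and this does not determine the Galois set. The atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} can detect Galois sets, but they are vector spaces and do not carry the Brauer class of a conic. We therefore lift atoms to sublattices of the topological K-theory $K(X)$.

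\begin{theorem}[see Theorem \ref{thm:blowup} and Proposition \ref{prop:At}]\label{intro:atoms}
Let $X$ be a smooth projective $\k$-rational threefold with $\k\subset\C$, or a smooth projective rational fourfold over $\k=\C$. The quantum cohomology of $X_\C$ converges. Its monodromy determines, up to mutations, a semiorthogonal decomposition of $K(X)$ whose components are cut out by correspondences defined over $\k$. These decompositions are compatible with Orlov's formula for blow ups in codimension two.
\end{theorem}

The input is Iritani's formal blow up formula \cite{Ir}. Its compatibility with Orlov's decomposition was expected; see the introduction of \cite{Ir}, and \cite{SS,HL}. It was established for certain toric blow ups in \cite{IrToric}, and the exceptional objects of the blow up of a point were treated in \cite{MX}. For surfaces, canonical decompositions of the derived category itself are constructed in \cite{ESS}. Our proof passes to Dubrovin's second structure connection \cite{Dub}. There Iritani's formula becomes a Riemann--Hilbert problem on two circles, which can be solved both for blow ups and for blow downs. Birkhoff factorization was used earlier to prove convergence in \cite{IrConv}.

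\subsection{Applications}

Theorem \ref{intro:three} extends the rationality centers of \cite{LSZ} to dimension three.

\begin{corollary}[see Corollary \ref{cor:centers}]
Let $X$ be a rational threefold over a field $\k$ of characteristic zero. Modulo the differences in Theorem \ref{intro:three}, the invariant $c(\phi)$ of a birational map $\phi\colon\P^3_\k\dto X$ depends only on $X$. Moreover, $c(\Bir(\P^3_\R))=0$.
\end{corollary}

The same method applies in dimension four.

\begin{theorem}[= Theorem \ref{thm:four}]\label{intro:four}
For every $\phi\in\Bir(\P^4_\C)$ we have
\[
c(\phi)=\sum_i\,[\P^1]\cdot([S_i]-[S_i']),
\]
where $S_i$ and $S_i'$ are K-nef surfaces, and a class in $K_0(S_i\times S_i')$ induces an isometry $K(S_i)\simeq K(S_i')$. The two surfaces have the same Kodaira dimension. If $S_i$ is a K3 or an abelian surface, then they are D-equivalent.
\end{theorem}

In particular ruled centers cancel. The closest earlier results are those of OpenAI \cite{OAI} and Gu\'er\'e \cite{Gu}, which control the integral transcendental lattices of the centers, and thus the essential invariant in the K3 case. Theorem \ref{intro:four} controls the whole lattice, including its algebraic and odd parts.

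\subsection{Remaining cases of the conjectures}

We read the conjectures as saying that every value of $c$ is a sum of differences of D-equivalent varieties. We do not determine which pairs occur. We do not treat positive characteristic. For $\P^4_\C$, we do not prove that the isometries in Theorem \ref{intro:four} come from derived equivalences when $S_i$ is Enriques, bielliptic or of positive Kodaira dimension.

\subsection*{Notation and conventions}
In Sections \ref{sec:atomic} and \ref{sec:blowup} and in the Appendix, varieties are smooth, projective, complex, of pure dimension at most four, and possibly disconnected. We write $H(X)=H^*(X,\C)$ and $\ii=\sqrt{-1}$.

\section{Atomic decompositions}\label{sec:atomic}

In this section we define atomic decompositions (Definition \ref{def:atomic}) and compute them for the varieties from which our inductions start. The framework is that of \cite{Dub,GGI,SS}.

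\subsection{Lattices and mutations}

Let $n=\dim X$. Let $K(X)$ be $K^0_{\rm top}(X)\oplus K^1_{\rm top}(X)$ modulo torsion, and put $V(X)=K(X)\otimes\C$. The Euler form $\chi(v,w)=\int\ch(v^\vee)\ch(w)\operatorname{td}_X$ is unimodular. It satisfies $\chi(v,w)=\chi(w,\sS v)$, where $\sS=(-1)^n\omega_X\otimes(-)$ is the Serre operator.

A \emph{semiorthogonal decomposition} $\langle V_1,\dots,V_m\rangle$ of $K(X)$ or $V(X)$ is a direct sum decomposition into $\Z/2$-graded pieces with $\chi(V_j,V_i)=0$ for $i<j$. A \emph{mutation} replaces $(V_i,V_{i+1})$ by $(V',V_i)$ or $(V_{i+1},V'')$, where $V'$ and $V''$ are the appropriate orthogonals in $V_i\oplus V_{i+1}$.

\begin{lemma}\label{lem:mutation}
Let $V(X)=\langle V_1,\dots,V_m\rangle$, and let $T_i$ be graded automorphisms with $\Ima(T_i-1)=V_i$. Suppose that $T_1\cdots T_m=\epsilon\sS$, where $\epsilon$ is a scalar on each parity. Then the Hurwitz move $(T_i,T_{i+1})\mapsto(T_iT_{i+1}T_i^{-1},T_i)$ and its inverse act on the subspaces $V_i$ by mutations.
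\end{lemma}

\begin{proof}
First let $m=2$, assuming only $\Ima(T_i-1)\subset V_i$. For $v\in V_2$ we have $T_2v\equiv\epsilon\sS v$ modulo $V_1$. As $\chi(V_2,V_1)=0$, it follows that $T_2|_{V_2}$ is $\epsilon$ times the Serre operator of $V_2$. The same argument with inverses applies to $T_1|_{V_1}$.

Applying this twice to grouped factors, we find that $T_iT_{i+1}$ acts on $V_i\oplus V_{i+1}$ as $\epsilon$ times its Serre operator $\sS'$. Hence $T_iV_{i+1}=\sS'V_{i+1}=V'$ and $T_{i+1}^{-1}V_i=\sS'^{-1}V_i=V''$.
\end{proof}

\subsection{Convergence}\label{ss:conv}

Write $\tau\in H^\ev(X)$ as $\tau_0+\tau_2+\tau'$ with $\tau'\in H^{\ge4}(X)$. Quantum multiplication by even classes is the series
\[
\star_\tau=\sum_d e^{\tau_2\cdot d}F_d(\tau'),
\]
where $d$ runs over effective numerical curve classes. By the dimension axiom, $F_d$ is a polynomial of degree at most $c_1(X)\cdot d+n$.

Fix an ample class $\omega$. We call $X$ \emph{convergent} if, for some $C$, the coefficients of $F_d$ are bounded by $C^{\omega\cdot d}$ for all $d\neq0$. A polynomial of degree $N$ bounded by $1$ on a fixed ball has coefficients at most $C^{N+1}$. Applying this in the variables $e^{\tau_2}$ and $\tau'$, we see that for any given $\tau^\circ$, the variety $X$ is convergent if and only if the product at $\omega\log t+\tau$ converges as a power series in $t$ and $\tau-\tau^\circ$.

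For convergent $X$, let $\Omega_X$ be the interior of the set of $\tau$ such that
\[
\sum_d|e^{\tau_2\cdot d}|\sup_{\|y\|\le\|\tau'\|}\|F_d(y)\|<\infty .
\]
It contains $\tau-c\,\omega$ for $c\gg0$. It is stable under shrinking $\tau'$, and its slice $\tau'=0$ is convex, so it is contractible.

We work with a group $G$ acting on $H^\ev(X)$, in one of two settings.
\begin{enumerate}
\item[(i)] $G$ is trivial.
\item[(ii)] $X$ is defined over $\k\subset\C$, algebraic cycles span $H^\ev(X)$, and $G=\operatorname{Gal}(\overline\k/\k)$ acts on cycle classes.
\end{enumerate}
In (ii) the action factors through a finite group. It preserves Gromov--Witten invariants, because virtual classes are cycles defined over $\k$. We take $\omega$ to be $G$-invariant. The set $\Omega_X^G$ of invariant points is nonempty and connected, by the argument just given.

\subsection{Monodromy}

Let $U$ be quantum multiplication by the Euler field $c_1(X)+\sum_k(1-k/2)\tau_k$, and let $\mu$ act on $H^k(X)$ by $(k-n)/2$. The quantum differential equation is
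\begin{equation}\label{eq:z}
z\partial_as=-a\star s\quad(a\in H^\ev(X)),\qquad z\partial_zs=(z^{-1}U-\mu)s .
\end{equation}
Following \cite{IrInt}, we label its solutions by $v\in V(X)$:
\[
s_v=L(\tau,z)\,z^{-\mu}z^{c_1(X)}\,\hG_X\Ch(v),\qquad \Ch=(2\pi\ii)^{\deg/2}\ch .
\]
Here $\hG_X=\prod\Gamma(1+\delta)$ over the Chern roots of $T_X$. The matrix $L=1+O(z^{-1})$ is the standard fundamental solution, equal to $e^{-\tau/z}$ up to terms with $d\ne0$. It is holomorphic on $\Omega_X\times(\P^1\setminus0)$. Replacing $\tau$ by $\tau-2\pi\ii\,c_1(\mathcal L)$ replaces $v$ by $v\otimes\mathcal L$. Replacing $z$ by $e^{2\pi\ii}z$ replaces $v$ by $\pm\sS^{-1}v$, the sign being the parity of $v$.

Fix a real number $\sigma>3$ with $2\sigma\notin\Z$, and put $\nu=\sigma-1-\mu$. Define the Borel transform termwise by
\[
\cB(e^{-u/z}z^a)=\frac{(\lambda-u)^{a+\sigma-1}}{\Gamma(a+\sigma)}\qquad(a\in\tfrac12\Z),
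\]
and extend it to powers of $\log z$ by differentiating in $a$. It is injective, and its definitions for different $u$ agree after expansion at $\lambda=\infty$. For a solution $s$ of \eqref{eq:z}, formal or not, we have
\begin{equation}\label{eq:R}
\cB(z^ks)=R_k\,\cB(s),\qquad R_0=1,\quad R_{k+1}=(\sigma+k-\mu)^{-1}(\lambda-U)R_k\quad(k\in\Z).
\end{equation}
Since $\cB(z^{-1}s)=\partial_\lambda\cB(s)$, the series $I_v=\cB(s_v)$ solve the second structure connection
\begin{equation}\label{eq:lambda}
(\lambda-U)\partial_\lambda I=\nu I,\qquad \partial_aI=-a\star\partial_\lambda I .
\end{equation}
They converge near the regular singular point $\lambda=\infty$ and give all the solutions. They continue analytically to the complement of the eigenvalues of $U$.

\begin{lemma}\label{lem:Laplace}
Suppose that the ray $u+\R_{>0}e^{\ii\theta}$ contains no eigenvalue of $U$. Suppose that along it $I_v$ has a convergent expansion $\cB(\hat s)$ at $u$, where $e^{u/z}\hat s$ is a series in the $z^a\log^jz$ with $a\ge-2$. Then $s_v$ has asymptotic expansion $\hat s$ as $z\to0$ with $\arg z=\theta$.
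\end{lemma}

\begin{proof}
After a shift we may assume $u=0$. Put $s=z^{-\sigma}\int e^{-\lambda/z}I_v\,d\lambda$, integrating along the ray. As $I_v$ vanishes at $0$, integration by parts shows that $s$ solves the equation in $z$, and that $z^{k+\sigma}s=\int e^{-\lambda/z}R_kI_v\,d\lambda$ for $k\ge0$.

Remove from $R_kI_v=\cB(z^ks_v)$ the finitely many terms with $a+\sigma>0$. The remainder is integrable along the ray, so $z^{k+\sigma}(s-s_v)$ is bounded as $z\to\infty$. This holds for all $k$, hence $s=s_v$. Now apply Watson's lemma.
\end{proof}

Let $\gamma$ be a path from an eigenvalue $u$ to $\infty$ which avoids the other eigenvalues and has a chosen limiting argument $\theta\in\R$. Continuing $I_v$ along $\gamma$, clockwise around $u$, and back gives $I_{T_\gamma v}$. We put $V_\gamma=\Ima(T_\gamma-1)$.

A \emph{distinguished system} consists of disjoint paths $\gamma_1,\dots,\gamma_m$, one for each distinct eigenvalue, with $\theta_1>\dots>\theta_m>\theta_1-2\pi$. For such a system,
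\[
T_{\gamma_1}\cdots T_{\gamma_m}=\pm e^{-2\pi\ii\sigma}\sS .
\]
The right side does not have the eigenvalue $1$, so the $V_{\gamma_i}$ span $V(X)$. We call $\tau\in\Omega_X^G$ \emph{generic} if the number of distinct eigenvalues is maximal on $\Omega^G_X$.

\begin{definition}\label{def:atomic}
The variety $X$ is \emph{atomic} if it is convergent and, for some generic $\tau$ and some distinguished system, the $V_{\gamma_i}$ are the complexifications of the components of a semiorthogonal decomposition of $K(X)$. We call this an \emph{atomic decomposition}.
\end{definition}

The generic points form the complement of a proper analytic subset of $\Omega_X^G$, hence a connected set. The operators $T_{\gamma_i}$ stay constant when $\tau$ and the paths move continuously in it. Two distinguished systems at one point differ by Hurwitz moves. So by Lemma \ref{lem:mutation}, \emph{if $X$ is atomic, then every generic point and every distinguished system give an atomic decomposition, and any two of these differ by mutations}.

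\subsection{Examples}

\begin{lemma}\label{lem:examples}
The following varieties are atomic, with the indicated decompositions.
\begin{enumerate}
\item $B$ of dimension at most two, with $K_B$ nef and with components permuted transitively by $G$: $\langle K(B)\rangle$.
\item $\P^n$: $\langle\Z[\cO],\dots,\Z[\cO(n)]\rangle$.
\item A disjoint union of lines permuted transitively by $G$: $\langle P_0,P_1\rangle$, where $P_m$ is spanned by the classes $[\cO(m)]$ of the components.
\item $B\times\P^1$ for a connected curve $B$ of positive genus: $\langle K(B)\boxtimes\cO,K(B)\boxtimes\cO(1)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the virtual dimension of the space of unpointed stable maps is negative for $d\ne0$. So the product is classical, and $U$ has a single eigenvalue.

For (2), convergence is known for all projective toric manifolds \cite{IrConv}. Take $\tau$ to be a large negative multiple of the hyperplane class. The eigenvalues are $ue^{-2\pi\ii k/(n+1)}$ for $0\le k\le n$, with $u>0$. The residue of \eqref{eq:lambda} at $u$ has rank one. Its trace is $\sigma-1$, because $U$ is self-adjoint and $\mu$ is skew-adjoint for the Poincar\'e pairing. So for the radial path $\gamma$ from $u$, the line $V_\gamma$ consists of the solutions $(\lambda-u)^{\sigma-1}\cdot(\text{holomorphic})$. By Lemma \ref{lem:Laplace}, the corresponding $e^{u/z}s_v$ is bounded as $z\to+0$. Such solutions are multiples of $s_{\cO}$, by Gamma conjecture I for $\P^n$ \cite[\S\S3, 5]{GGI}. Translating $\tau$ by $-2\pi\ii\,c_1(\cO(k))$ rotates the picture, so the radial path of argument $-2\pi k/(n+1)$ gives $\C[\cO(k)]$. This proves (2), and (3) follows.

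In (4) all rational curves lie in fibers over $B$, and only finitely many $F_d$ are nonzero. The class of a fiber is nilpotent, so $U$ has at most two eigenvalues. For $\tau\in H^2(\P^1)$ we have
\[
s_{v\boxtimes w}=z^{-\mu_B}z^{c_1(B)}\hG_B\Ch(v)\otimes s_w .
\]
Thus $I_{v\boxtimes w}$ is a combination of the solutions $I_w$ of $\P^1$, with $\sigma$ shifted by half-integers, and of their derivatives in $\sigma$. The result of (2) holds for all these $\sigma$. So the two radial paths give subspaces of $V(B)\boxtimes\cO$ and $V(B)\boxtimes\cO(1)$. These inclusions are equalities because the subspaces span.
\end{proof}

\section{Atomic decompositions of blow ups}\label{sec:blowup}

Let $\varphi\colon Y\to X$ be the blow up of a smooth center $\iota\colon Z\hookrightarrow X$ of pure codimension two. In setting (ii), $Z$ is a curve defined over $\k$. Let $N$ be the normal bundle, $\rho=c_1(N)$, and let $j\colon E\hookrightarrow Y$ and $\pi\colon E\to Z$ be the natural maps from the exceptional divisor. Put
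\[
\psi(v)=j_*\big(\pi^*(v\otimes\det N^\vee)\otimes\cO_E(E)\big).
\]
By Orlov's formula \cite{Or}, $\psi$ and $\varphi^*$ preserve $\chi$, and $K(Y)=\langle\psi K(Z),\varphi^*K(X)\rangle$. The goal of this section is the following result.

\begin{theorem}\label{thm:blowup}
Assume that $Z$ is atomic. Then $X$ is atomic if and only if $Y$ is. In this case, an atomic decomposition of $Y$ is obtained by applying $\psi$ to one of $Z$ and $\varphi^*$ to one of $X$.
\end{theorem}

We recall Iritani's theorem in \S\ref{ss:Iritani} and transfer it to \eqref{eq:lambda} in \S\ref{ss:local}. We deduce convergence in \S\ref{ss:RH} and identify the lattices in \S\ref{ss:lattices}.

\subsection{Iritani's theorem}\label{ss:Iritani}

Let $x=(t,\tilde\tau)$ with $\tilde\tau\in H^\ev(Y)$. A superscript $\circ$ denotes the value at $x=0$, keeping any dependence on $\log t$.

\begin{theorem}[{\cite[Theorem 5.18]{Ir}, see also \cite[\S2]{IrNotes}}]\label{thm:Iritani}
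There are series $\tau\in H^\ev(X)[q^{\pm1}][[x]]$ and $\varsigma\in H^\ev(Z)[q^{\pm1}][[x]]$, and a parity preserving isomorphism
\[
\Theta=(\Theta_X,\Theta_Z)\colon H(X)\oplus H(Z)\to H(Y)
\]
with coefficients in $\C[q^{\pm1}][[z,x]]$, with the following properties.
\begin{enumerate}
\item[(a)] In the variables $z,q,x$, the map $\Theta$ intertwines the equations \eqref{eq:z} of $X$ at $\omega\log t+\tau$ and of $Z$ at $\iota^*\omega\log t-\rho\log q+\varsigma$ with that of $Y$ at $\varphi^*\omega\log t-E\log q+\tilde\tau$.
\item[(b)] The map $x\mapsto(t,\tau-\tau^\circ,\varsigma-\varsigma^\circ)$ is an invertible change of variables.
\item[(c)] We have
\[
\tau^\circ=O(q^{-1}),\qquad\varsigma^\circ=-q+\pi\ii\rho+O(q^{-1}),\qquad\Theta^\circ=(\varphi^*,-\ii\,j_*\pi^*)+O(q^{-1}).
\]
With $\deg q=\deg z=2$, the classes $\tau^\circ,\varsigma^\circ$ are homogeneous of degree $2$, and $\Theta^\circ_X,\Theta^\circ_Z$ are homogeneous of degrees $0$ and $2$.
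\item[(d)] The maps $\tau$ and $\varsigma$ are $G$-equivariant.
\end{enumerate}
\end{theorem}

Here $\Theta$ is the inverse of Iritani's $\Psi$. The references give (a)--(c) for connected $Z$. We deduce the general case, and (d), in Appendix \ref{app}.

For $W\in\{X,Y,Z\}$, let $S_W$ be the matrix $v\mapsto s_v$ at the point given in (a). Write $S_W=M_WS_W^\circ$. Then $M_W=1+\sum_{k\ge1}M_{W,k}z^{-k}$ is the unique series in $x$ with $M_W^\circ=1$ and
\begin{equation}\label{eq:M}
z\,\xi M_W=M_WC^\circ_\xi-C_\xi M_W\qquad(\xi=t\partial_t,\ \partial_{\tilde\tau}).
\end{equation}
Here $C_\xi$ is quantum multiplication in the direction $\xi$. The operator $C^\circ_\xi$ is cup product with $\omega$ for $\xi=t\partial_t$, and is zero otherwise. Cup product with $\omega$ is nilpotent, so each coefficient of $M_W$ in $x$ is a polynomial in $z^{-1}$. By \eqref{eq:M}, the derivatives of $M_{W,1}$ recover the quantum product. Moreover, $-M_{W,1}(1)$ equals $\tau-\tau^\circ$, $\tilde\tau$ or $\varsigma-\varsigma^\circ$ respectively. Finally,
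\begin{equation}\label{eq:Birkhoff}
\Theta_WM_W=M_Y\Theta_W^\circ\qquad(W=X,Z),
\end{equation}
since both sides solve the same equation of type \eqref{eq:M} and agree at $x=0$.

Identify $H(X)\oplus H(Z)$ with $H(Y)$ by $(a,b)\mapsto\varphi^*a+j_*\pi^*b$, and let $\Pi$ be the projector onto the second summand. Then $E\cup(a,b)=(-\iota_*b,\ \iota^*a+\rho b)$.

At $x=0$ only multiples of a fiber of $\pi$ are counted. The two-pointed moduli space of the fiber class is $E\times_ZE$, and is unobstructed. For higher multiples the virtual dimension exceeds $\dim E\times_ZE$, so they contribute nothing. Hence at $x=0$
\begin{equation}\label{eq:exc}
E\star{}=E\cup{}+q\Pi,\qquad U_Y^\circ=c_1(Y)\cup{}-q\Pi .
\end{equation}
Both operators are triangular for the filtration by degree, with diagonal parts $\pm q\Pi$.

\subsection{Local comparison}\label{ss:local}

From now on $q=1$. Put $u_X=0$ and $u_Z=-1$. For $W=X,Z$ the operator $U_W^\circ-u_W$ raises degrees, and $U_Y^\circ$ has the eigenvalues $u_X$ and $u_Z$. By \eqref{eq:R},
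\[
I_v^W=P_WI_v^{W\circ},\qquad P_W=1+\sum_{k\ge1}M_{W,k}R^\circ_{W,-k}\qquad(W=X,Y,Z).
\]
Thus $P_W$ transforms the equation in $\lambda$ at $x=0$ into the equation at $x$. It is a series in $x$ with $P_W^\circ=1$. Its coefficients are rational in $\lambda$, with poles only at the eigenvalues of $U_W^\circ$, and $P_W=1+M_{W,1}\nu/\lambda+O(\lambda^{-2})$.

\begin{proposition}\label{prop:local}
Let $\{W,W'\}=\{X,Z\}$. There is a series in $x$
\[
\bA_W=(A_W,A'_W)\colon H(W)\oplus H(W')\to H(Y)
\]
with coefficients holomorphic on the disc $|\lambda-u_W|<1$, such that $\bA_W^\circ$ is invertible on this disc and
\begin{equation}\label{eq:local}
P_Y\bA_W^\circ=\bA_W(P_W\oplus1).
\end{equation}
Moreover, $A_W^\circ I_v^{W\circ}=\cB(\Theta^\circ_WS_W^\circ v)$, and the columns of $A_W'^\circ$ solve the equation in $\lambda$ of $Y$ at $x=0$.
\end{proposition}

\begin{proof}
Write $\Theta_W=\sum_{k\ge0}\Theta_{W,k}z^k$ and put $A_W=\sum_k\Theta_{W,k}R_{W,k}$. Modulo $(\lambda-u_W,x)$, every factor of $R_{W,k}$ raises degrees. So the sum converges in the ring of formal series in $\lambda-u_W$ and $x$.

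Multiply \eqref{eq:Birkhoff} by $S_W^\circ$ and apply $\cB$. By \eqref{eq:R} we obtain $A_WP_W=P_YA_W^\circ$, and also the formula for $A^\circ_WI^{W\circ}_v$. The latter is a formal solution of the equation of $Y$ at $x=0$. By \eqref{eq:exc} this equation is triangular, with diagonal blocks
\[
(\lambda-u_W)\partial_\lambda-\nu_W\qquad\text{and}\qquad(\lambda-u_{W'})\partial_\lambda-\nu_{W'} .
\]
So it is regular singular, and $A_W^\circ$ is holomorphic on the disc. The coefficients of $A_W=P_YA_W^\circ P_W^{-1}$ are then holomorphic as well, since they are power series in $\lambda-u_W$.

The eigenvalues of $\nu$ are not integers. Hence both diagonal blocks are surjective on holomorphic germs at $u_W$, with kernels of dimensions $0$ and $\dim H(W')$. Both are also injective on polar parts. By the first property, the holomorphic solutions at $x=0$ form a space of dimension $\dim H(W')$. Let $A_W'^\circ$ be a basis of it, and put $A_W'=P_YA_W'^\circ$. This series solves the equation in $\lambda$ of $Y$. By the second property and induction on the order in $x$, its coefficients have no pole at $u_W$. This proves \eqref{eq:local}.

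The solutions $A_W^\circ I_v^{W\circ}$ are nonzero for $v\ne0$ and have nonintegral exponents. Together with $A_W'^\circ$ they therefore give a basis of solutions. By triangularity, its determinant is a constant multiple of $(\lambda-u_W)^{\tr\nu_W}(\lambda-u_{W'})^{\tr\nu_{W'}}$. The first factor is, up to a constant, the determinant of $I^{W\circ}$. So $\det\bA_W^\circ$ has no zero on the disc.
\end{proof}

\subsection{Convergence}\label{ss:RH}

We regard $P_X$, $P_Y$ and $P_Z$ as series in their own variables, namely $(t,\tau-\tau^\circ)$, $x$ and $(t,\varsigma-\varsigma^\circ)$.

\begin{lemma}\label{lem:criterion}
If $W$ is convergent, then the point in Theorem \ref{thm:Iritani}(a) lies in $\Omega_W$ for small values of these variables with $t\ne0$, and $P_W$ converges uniformly for $\lambda$ in compact subsets of $\P^1\setminus\{0,-1\}$. Conversely, if $P_W$ converges near $\lambda=\infty$, then $W$ is convergent.
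\end{lemma}

\begin{proof}
Convergence of $W$ is equivalent to convergence of its product in these variables, and implies the claim about $\Omega_W$. For $X$ and $Z$ this was noted in \S\ref{ss:conv}. For $Y$, take an ample class $\tilde\omega=m\varphi^*\omega-E$. Suppose that a curve class $d$ contributes to a term of degree $k$ in $t$ and degree $l$ in $\tilde\tau'$. By the dimension axiom, each of $\tilde\omega\cdot d$ and $k+l$ is bounded by an affine function of the other. So the argument of \S\ref{ss:conv} applies again.

If the product converges, then along the radial vector field $P_W$ satisfies a linear equation with holomorphic coefficients and a singularity of the first kind at the origin. Formal solutions of such equations converge. Conversely, $P_W$ determines $M_{W,1}$, whose derivatives give the product.
\end{proof}

Let $D_W$ be the closed disc of radius $1/4$ about $u_W$.

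\begin{proposition}\label{prop:conv}
Assume that $Z$ is convergent. Then $X$ is convergent if and only if $Y$ is. In this case $\tau$ and $\varsigma$ converge, and $\bA_W$ converges on $D_W$.
\end{proposition}

\begin{proof}
Consider H\"older continuous matrix functions on the boundary of one or both discs. This Banach algebra is the direct sum of two closed subalgebras: the functions holomorphic inside, and those holomorphic outside and vanishing at $\infty$. By the implicit function theorem, a holomorphic family $J$ with $J^\circ=1$ factors holomorphically as $J_+J_-$, with $J_+$ holomorphic inside, $J_-$ holomorphic outside, and $J_-(\infty)=1$. Such a factorization is unique even among formal series with $J_\pm^\circ=1$.

Suppose that $X$ is convergent. By \eqref{eq:local}, on $\partial D_X\cup\partial D_Z$ we have
\[
\bA_W^\circ(P_W\oplus1)(\bA_W^\circ)^{-1}=(\bA_W^\circ\bA_W^{-1})\cdot P_Y .
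\]
The left side converges in $(t,\tau-\tau^\circ,\varsigma-\varsigma^\circ)$, and the right side is its factorization. So $P_Y$ and $\bA_W$ converge in these variables, and so does $\tilde\tau=-M_{Y,1}(1)$. By Theorem \ref{thm:Iritani}(b) the change of variables is biholomorphic. Hence $Y$ is convergent by Lemma \ref{lem:criterion}.

Suppose that $Y$ is convergent. On $\partial D_X$ we have
\[
(\bA_X^\circ)^{-1}P_Y\bA_X^\circ=((\bA_X^\circ)^{-1}\bA_X)\cdot(P_X\oplus1).
\]
So $P_X$ converges in $x$, and hence so does $\tau$. As $x\mapsto(t,\tau)$ is a submersion, $P_X$ converges in its own variables. Thus $X$ is convergent.
\end{proof}

\subsection{Identification of the lattices}\label{ss:lattices}

The function $A_W^\circ I_v^{W\circ}$ solves the equation of $Y$ at $x=0$. Continue it to $\infty$ along the ray from $u_W$ of argument $0$ if $W=X$, and of argument $\pi$ if $W=Z$. The result is $I^{Y\circ}_{e_W(v)}$ for a linear map $e_W\colon V(W)\to V(Y)$.

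\begin{proposition}\label{prop:lattices}
We have $e_X=\varphi^*$, and $e_Z$ is a nonzero multiple of $\psi$.
\end{proposition}

\begin{proof}
Both solutions satisfy the same equation in $\log t$, so we may take $\log t=0$. Put $w=q/z$. By \eqref{eq:exc} and homogeneity,
\[
z^\mu S_Y^\circ v=z^{\varphi^*c_1(X)}\,\Phi(w)\,\hG_Y\Ch(v),
\]
where $\Phi=(1+O(w))w^E$ is the fundamental solution of
\begin{equation}\label{eq:w}
w\partial_wf=(E+w\Pi)f .
\end{equation}
The component of lowest degree of a nonzero solution of \eqref{eq:w} is $(a,e^wb)$, with $a$ and $b$ constant. So a solution vanishes if it is $o(1)$ as $w\to+\infty$, or $o(e^w)$ as $w\to-\infty$.

On the ray $\arg z=\pi$ write $w=e^{-\pi\ii}y$ with $y>0$. By Lemma \ref{lem:Laplace}, $S_Y^\circ e_W(v)$ is asymptotic to $\Theta_W^\circ S_W^\circ v$ on the relevant ray. By Theorem \ref{thm:Iritani}(c), this gives
\begin{equation}\label{eq:asymp}
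\begin{aligned}
\Phi(w)\hG_Y\Ch(e_Xv)&=\varphi^*(\hG_X\Ch(v))+o(1)&&(w\to+\infty),\\
\Phi(w)\hG_Y\Ch(e_Zv)&=-\ii\,e^{-y}j_*\pi^*\big(y^\rho\,\hG_Z\Ch(v\otimes\det N^\vee)\big)+o(e^{-y})&&(y\to+\infty).
\end{aligned}
\end{equation}
It remains to find the solutions with these asymptotics.

Let $\delta_1,\delta_2$ be the Chern roots of $N$. Put $\Gamma_N(\xi)=\Gamma(\xi+\delta_1)\Gamma(\xi+\delta_2)$ and $e(\xi)=(\xi+\delta_1)(\xi+\delta_2)$. For an $H(Z)$-valued function $g$, put
\[
\langle g\rangle=\frac1{2\pi\ii}\int_{\operatorname{Re}\xi=1/2}\big(\iota_*g(\xi),\ \xi g(\xi)\big)\,d\xi\ \in H(Y).
\]
For $a\in H(X)$ and $b\in H(Z)$, define
\[
f_X(a)=\varphi^*a+\Big\langle\frac{\Gamma_N(\xi)\Gamma(-\xi)}{\Gamma_N(1)}\,w^{-\xi}\iota^*a\Big\rangle,\qquad
f_Z(b)=\Big\langle\frac{\Gamma_N(\xi)}{\Gamma(1+\xi)}\,y^{-\xi}b\Big\rangle .
\]
Both solve \eqref{eq:w}. To see this, use $\iota^*\iota_*=\delta_1\delta_2$ and $e(\xi)\Gamma_N(\xi)=\Gamma_N(1+\xi)$, and shift the contour by $1$. For $f_X$, the residue at $\xi=1$ cancels the term $\iota^*a$. At infinity,
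\[
f_X(a)=\varphi^*a+O(w^{-1/2}),\qquad f_Z(b)=e^{-y}(j_*\pi^*+O(y^{-1}))\,y^\rho b .
\]
The first estimate is immediate. The second is the classical one for the confluent hypergeometric function:
\[
\frac1{2\pi\ii}\int\frac{\Gamma_N(\xi)}{\Gamma(\xi+c)}\,y^{-\xi}d\xi=e^{-y}y^{\rho-c}(1+O(y^{-1})).
\]

As $w\to0$, the leading terms come from the residue at $\xi=0$. Put $h=-E|_E$. For a power series $p$ with coefficients in $H(Z)$, the relation $e(h)=0$ gives
\[
j_*p(h)=\operatorname{Res}_{\xi=0}\ \big(\iota_*p(\xi),\ \xi p(\xi)\big)/e(\xi).
\]
Thus $f_Z(b)=\Phi(w)\,j_*\big(\Gamma_N(1+h)\,e^{-\pi\ii h}\,\Gamma(1+h)^{-1}b\big)$. Now
\[
\hG_Y|_E=\hG_Z\,\Gamma(1-h)\,\Gamma_N(1+h),\qquad\frac{e^{-\pi\ii h}}{\Gamma(1+h)}=\Gamma(1-h)\,\frac{1-e^{-2\pi\ii h}}{2\pi\ii h}.
\]
So Riemann--Roch for $j$ gives
\[
2\pi\ii\,f_Z(\hG_Z\Ch(v))=\Phi(w)\,\hG_Y\Ch\big(j_*(\pi^*v\otimes\cO_E(E))\big).
\]

For $f_X$, consider the ring homomorphism
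\[
r\colon\C+\xi H^\ev(Z)[[\xi]]\to H(Y),\qquad r(p)=p(0)-j_*\frac{p(h)-p(0)}h .
\]
The rational function $(\iota_*,\xi)/\xi e(\xi)$ has residue zero, so the residue formula gives
\[
f_X(a)=\Phi(w)\;r\big(\Gamma(1-\xi)\Gamma_N(1+\xi)/\Gamma_N(1)\big)\,\varphi^*a .
\]
Porteous' formula \cite[Theorem 15.4]{Fu} says that the total Chern class of $T_Y-\varphi^*T_X$ is $r\big((1-\xi)e(1+\xi)/e(1)\big)$. As $r$ is a ring homomorphism, the analogous formula holds for every multiplicative class. So the factor above is $\hG_Y/\varphi^*\hG_X$, and
\[
f_X(\hG_X\Ch(v))=\Phi(w)\,\hG_Y\Ch(\varphi^*v).
\]
Comparing with \eqref{eq:asymp} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
By Proposition \ref{prop:conv} we may assume that all three varieties are convergent. Fix a small $t>0$. The map $\tilde\tau\mapsto(\tau,\varsigma)$ is a $G$-equivariant local biholomorphism. So we can choose a small invariant $\tilde\tau$ for which the three points in Theorem \ref{thm:Iritani}(a) are all generic.

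The map $\Theta|_{z=0}$ conjugates $U_X\oplus U_Z$ to $U_Y$. So the eigenvalues of $U_Y$ are those of $U_X$, which lie in $D_X$, and those of $U_Z$, which lie in $D_Z$. Choose distinguished systems for $Z$ and $X$ that run inside these discs and then follow the rays of arguments $\pi$ and $0$ closely. Together, in this order, they form a distinguished system for $Y$.

By \eqref{eq:local}, on $\partial D_W$ a basis of solutions for $Y$ is given by the functions $A_WI_v^W=I^Y_{e_W(v)}$ and the columns of $A_W'$. Both $A_W$ and $A_W'$ are holomorphic on $D_W$. Hence $V_\gamma(Y)=e_W(V_\gamma(W))$ for each path $\gamma$ starting in $D_W$.

If $X$ is atomic, Proposition \ref{prop:lattices} and Orlov's formula show that $Y$ is atomic, with the stated decomposition. If $Y$ is atomic, the components coming from $D_X$ form a semiorthogonal decomposition of $\varphi^*V(X)\cap K(Y)=\varphi^*K(X)$. So $X$ is atomic.
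\end{proof}

\section{Factorization centers}\label{sec:centers}

In this section we attach to each component of an atomic decomposition an invariant over the ground field. We then prove the main results, Theorems \ref{thm:three} and \ref{thm:four}. Varieties are smooth and projective over a field $\k$ of characteristic zero.

\subsection{Reduction to codimension two}

\begin{lemma}\label{lem:WF}
In dimension at most four, every birational map $\phi$ is a composition of blow ups and blow downs along smooth irreducible centers $Z_i$ of codimension two. For such a factorization,
\[
c(\phi)=[\P^1]\cdot\sum_i\epsilon_i[Z_i],
\]
where $\epsilon_i=1$ for a blow up and $\epsilon_i=-1$ for a blow down.
\end{lemma}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to treat the blow up of one smooth center $Z\subset X$ of codimension at least three. This is a closed point, or a curve in a fourfold. By Bertini's theorem, two general hypersurfaces of large degree through $Z$ meet in a smooth $Z'$ of codimension two.

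The blow up of $\Bl_ZX$ along the strict transform of $Z'$ equals the blow up of $\Bl_{Z'}X$ along the preimage of $Z$. Indeed, both are the blow up of the product of the two ideals. That preimage is smooth of dimension $\dim Z+1$, so we conclude by induction on the codimension. The formula follows from the additivity of $c$.
\end{proof}

\subsection{Blocks}

In this subsection $\k\subset\C$, and $K(A)$ means $K(A_\C)$. A map $K(A)\to K(B)$ is \emph{algebraic} if it is the Fourier--Mukai transform with a kernel in $K_0(A\times_\k B)$. Algebraic maps are closed under sums, compositions, and left and right adjoints for $\chi$.

A \emph{block} is a sublattice $P\subset K(A)$ on which $\chi$ is unimodular and whose projector $p$ is algebraic. Here $p\colon K(A)\to P$ is defined by $\chi(v,pw)=\chi(v,w)$ for $v\in P$. Two blocks are \emph{equivalent} if an algebraic map restricts to an isometry between them.

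\begin{lemma}\label{lem:blocks}
If $P$ is a block and $f$ is an algebraic map preserving $\chi$ on $P$, then $f(P)$ is a block and $f|_P$ has an algebraic inverse. A mutation of a decomposition into blocks replaces one block by an equivalent block.
\end{lemma}

\begin{proof}
Let $f^\dagger$ be the right adjoint. Then $pf^\dagger$ inverts $f|_P$, and $fpf^\dagger$ is the projector onto $f(P)$. The two mutations through $P$ are the isometries given by $1-p$ and by its left adjoint.
\end{proof}

Let $C$ be a conic over a finite extension $\F/\k$. The lattices $P_m(C)$ of Lemma \ref{lem:examples}(3) are blocks. Indeed, the kernel of the projector is the line bundle of bidegree $(-m,m)$ on $C\times_\F C$, and this is the $m$-th power of $\cO(\Delta)\otimes\mathrm{pr}_1^*\omega_C$. The other components in Lemma \ref{lem:examples} are clearly blocks.

\begin{proposition}\label{prop:At}
Let $X$ be an irreducible curve or a $\k$-rational threefold, in setting \textup{(ii)}. Alternatively, let $\k=\C$ and let $X$ be an irreducible surface or a rational fourfold, in setting \textup{(i)}. Then $X$ is atomic, and the components of its atomic decompositions are blocks. The formal sum $\At(X)$ of their equivalence classes does not depend on the decomposition. For a smooth irreducible center $Z$ of codimension two,
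\[
\At(\Bl_ZX)=\At(X)+\At(Z).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:blocks}, if one atomic decomposition consists of blocks then all do, and they give the same sum. In Theorem \ref{thm:blowup}, the maps $\psi$ and $\varphi^*$ are algebraic and preserve $\chi$, and $\varphi_*$ is algebraic and inverts $\varphi^*$. So if the assertion holds for $Z$, then it holds for $X$ if and only if it holds for $\Bl_ZX$, and the formula follows.

Points and curves are covered by Lemma \ref{lem:examples}. Every complex surface is birational to $\P^2$, to $B\times\P^1$ with $B$ of positive genus, or to a K-nef surface. So Lemmas \ref{lem:examples} and \ref{lem:WF} give the result for surfaces. They then give it for rational threefolds and fourfolds, starting from $\P^3$ and $\P^4$. Note that the even cohomology of a rational threefold is spanned by algebraic cycles, by the blow up formula.
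\end{proof}

\begin{proposition}\label{prop:Torelli}
Let $C$ and $C'$ be irreducible curves over $\k$, with fields of constants $\F$ and $\F'$.
\begin{enumerate}
\item Suppose that they have genus zero and that $P_m(C)$ is equivalent to $P_{m'}(C')$. Then some $\k$-isomorphism $\F\simeq\F'$ identifies $m[C]\in\Br(\F)$ with $m'[C']\in\Br(\F')$.
\item Suppose that they have positive genus and that $K(C)$ is equivalent to $K(C')$. Then either $C\simeq C'$, or they have genus one and $C'\simeq\Pic^a(C/\F)$ with $a$ prime to the index of $C$. In the latter case they are D-equivalent.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi\in K_0(C\times_\k C')$ induce the equivalence.

(1) Composing with the projector, we may assume that $\xi$ factors through it. Both lattices are positive definite, with orthonormal bases indexed by the geometric components. So $\xi$ induces a bijection between the components. It is Galois equivariant because $\xi$ is defined over $\k$, and it thus identifies $\F$ with $\F'$.

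A class in $K_0(\P^1\times\P^1)$ is determined by its Fourier--Mukai transform. So over $\C$, the restriction of $\xi$ to a pair of matched components is $\pm[\cO(-m,m')]$. Therefore $\det\xi$ is a line bundle of bidegree $\pm(-m,m')$ on $C\times_\F C'$. The obstruction to the existence of such a line bundle over $\F$ is $m'[C']-m[C]\in\Br(\F)$, which must therefore vanish.

(2) The odd part of $K(C)$ is $H^1(C_\C,\Z)$, and up to sign $\chi$ is the intersection form. The kernel $\xi$ acts on it through $c_1(\xi)$. So the line bundle $\det\xi$ induces a $\k$-isomorphism of principally polarized abelian varieties $\Pic^0_{C/\k}\simeq\Pic^0_{C'/\k}$. Over $\overline\k$ it matches their indecomposable factors, which are the Jacobians of the components. This identifies $\F$ with $\F'$, and gives an isomorphism $f$ of polarized Jacobians over $\F$. In genus at least two, Serre's form of the Torelli theorem \cite{Se} gives $C\simeq C'$.

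In genus one, identify both Jacobians with one elliptic curve $J$ by $f$. The line bundle $\det\xi$ on $C\times_\F C'$ defines an isomorphism $C'\simeq\Pic^a(C)$ for some $a$. Thus $[C']=\pm a[C]$ in $H^1(\F,J)$. The inverse equivalence induces $f^{-1}$, and shows likewise that $[C]$ is a multiple of $[C']$. So $a$ is prime to the order of $[C]$, which has the same prime factors as the index. Then $C'$ is a fine moduli space of line bundles on $C$, and the universal bundle gives a derived equivalence \cite[\S2.2]{AKW}.
\end{proof}

\subsection{Threefolds}

\begin{theorem}\label{thm:three}
Let $\k$ be a field of characteristic zero and let $\phi\in\Bir(\P^3_\k)$. Then $c(\phi)$ is a sum of terms $[\P^1]\cdot([C]-[\Pic^a(C)])$, where $C$ is a curve of genus one over a finite extension of $\k$ and $a$ is prime to its index.
\end{theorem}

\begin{proof}
Choose a factorization as in Lemma \ref{lem:WF}. It is defined over a finitely generated subfield of $\k$, and the conclusion for its centers is preserved by base change to $\k$. So we may assume $\k\subset\C$. All the intermediate threefolds are $\k$-rational. Since the factorization starts and ends at $\P^3$, Proposition \ref{prop:At} gives
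\begin{equation}\label{eq:relation}
\sum_i\epsilon_i\At(Z_i)=0 .
\end{equation}
A center of genus zero contributes the blocks $P_0(Z_i)$ and $P_1(Z_i)$, which have no odd part. A center of positive genus contributes the single block $K(Z_i)$, which has a nonzero odd part. So \eqref{eq:relation} holds separately for the two kinds of centers.

By Proposition \ref{prop:Torelli}(1), the relation in genus zero reads
\[
\sum_i\epsilon_i\big((\F_i,0)+(\F_i,[Z_i])\big)=0
\]
in the free abelian group on $\k$-isomorphism classes of pairs consisting of a finite extension and a Brauer class. A conic is determined by its Brauer class. So the terms with nonzero class show that the nonsplit conics cancel. The remaining terms then show that the curves $\P^1_{\F}$ cancel.

The relation in positive genus pairs each center blown up with a center blown down that has an equivalent block. We conclude by Proposition \ref{prop:Torelli}(2).
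\end{proof}

\begin{corollary}\label{cor:centers}
Let $\k$ have characteristic zero. For birational maps $\phi,\phi'\colon\P^3_\k\dto X$, the difference $c(\phi)-c(\phi')$ is a sum as in Theorem \ref{thm:three}. If every curve of genus one over every finite extension of $\k$ has period $1,2,3,4$ or $6$, then $c(\Bir(\P^3_\k))=0$. This applies to real closed fields and to pseudo algebraically closed fields.
\end{corollary}

\begin{proof}
For the first claim, apply the theorem to $\phi'^{-1}\phi$. For the listed periods we have $a\equiv\pm1$ modulo the period, so $\Pic^a(C)\simeq C$. The period is at most two over a real closed field, and is one over a pseudo algebraically closed field.
\end{proof}

\subsection{Fourfolds}

\begin{theorem}\label{thm:four}
For $\phi\in\Bir(\P^4_\C)$, the invariant $c(\phi)$ is a sum of terms $[\P^1]\cdot([S]-[S'])$, where $S$ and $S'$ are K-nef surfaces and the blocks $K(S)$ and $K(S')$ are equivalent. Such surfaces have the same Kodaira dimension. If $S$ is a K3 or an abelian surface, they are D-equivalent.
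\end{theorem}

\begin{proof}
We again have \eqref{eq:relation}, now with surfaces $Z_i$. Up to a multiple of the block of a point, $\At(Z_i)$ is
\begin{itemize}
\item zero, if $Z_i$ is rational;
\item twice the class of $K(B)$, if $Z_i$ is ruled over a curve $B$ of positive genus;
\item the class of $K(S)$, if $Z_i$ has a K-nef minimal model $S$.
\end{itemize}
The even parts of the blocks of a point, a curve and a surface have ranks $1$, $2$ and at least $3$, so these types do not mix. The irrational ruled centers cancel by Proposition \ref{prop:Torelli}(2). The non-ruled centers are paired as claimed. Counting Picard numbers gives $\sum\epsilon_i=0$, so the rational centers cancel as well.

An isometry commutes with the Serre operators. The Kodaira dimension of a K-nef surface is the largest $k$ with $(\sS-1)^k\ne0$, so it is preserved. The four classes of surfaces of Kodaira dimension zero are distinguished by the rank of the even part, which is $24$, $12$, $8$ or $4$. If $S$ is K3 or abelian, then $S'$ is therefore of the same class, and we obtain a Hodge isometry of Mukai lattices. By the derived Torelli theorem of Mukai and Orlov \cite[Theorem 5.1]{BM}, the surfaces are D-equivalent.
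\end{proof}

\appendix
\section{Disconnected centers and equivariance}\label{app}

Centers that are irreducible over $\k$ may be disconnected over $\C$. Here we derive Theorem \ref{thm:Iritani} in general from the connected case. We use the reconstruction method of \cite[\S5.8]{Ir} and \cite[\S3]{IrNotes}.

\subsection{Uniqueness}
Suppose that data satisfying (a)--(c) are given. The series
\[
z^\mu\Theta^\circ_Xe^{-\tau^\circ/z}z^{-\mu}\qquad\text{and}\qquad z^\mu\Theta^\circ_Ze^{-\varsigma^\circ/z}z^{-\mu}w^\rho
\]
are formal solutions of \eqref{eq:w} at $w=\infty$. By triangularity they are determined by their leading terms, which are prescribed by (c). In turn they determine $\tau^\circ$, $\varsigma^\circ$ and $\Theta^\circ$, because $\Theta^\circ$ and its inverse contain no negative powers of $z$. Next, \eqref{eq:Birkhoff} reads
\begin{equation}\label{eq:recon}
\Theta^\circ(M_X\oplus M_Z)(\Theta^\circ)^{-1}=(\Theta^\circ\Theta^{-1})\cdot M_Y .
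\end{equation}
This is the unique factorization of the left side into nonnegative and negative powers of $z$. It determines $\Theta$ and $\tilde\tau=-M_{Y,1}(1)$ as functions of $(t,\tau,\varsigma)$. On even cohomology all the inputs are $G$-equivariant, which proves (d).

Now let $Z$ be connected. Every solution of \eqref{eq:w} is constant modulo $j_*H(E)$, and $\varphi^*a$ is a solution when $\iota^*a=0$. By the uniqueness just proved, it follows that:
\begin{itemize}
\item $\tau^\circ\in\iota_*H(Z)$;
\item $\Theta^\circ\equiv(\varphi^*,0)$ modulo $j_*H(E)$;
\item $\Theta_X^\circ a=\varphi^*a$ when $\iota^*a=0$.
\end{itemize}
Hence, for $C\in\End H(X)$,
\begin{equation}\label{eq:locality}
\Theta^\circ(C\oplus0)(\Theta^\circ)^{-1}=\varphi^*C\varphi_*\qquad\text{whenever }\iota^*C=0\text{ and }C\iota_*=0 .
\end{equation}

\subsection{Composing blow ups}
Let $Z=Z_1\sqcup\dots\sqcup Z_m$, and let $Y_l$ be the blow up of the first $l$ components. Iritani's theorem for $Y_l\to Y_{l-1}$ keeps all Novikov variables of $Y_{l-1}$, and so does \eqref{eq:recon}. We specialize them to $t,q_1,\dots,q_{l-1}$, where $q_k$ records the degree of $-E_k$. Let $\tau_l^\circ,\varsigma_l^\circ,\Theta_l^\circ$ be the initial data; they depend on $q_l$.

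Let $\beta$ be a parameter in $\sum_{k>l}\iota_*H^\ev(Z_k)$, and consider the locus
\[
t=0,\qquad\tau=\tau^\circ_l+\beta,\qquad\varsigma=\varsigma^\circ_l .
\]
On it, the only curves counted on $Y_{l-1}$ lie in $E_1,\dots,E_{l-1}$, and $\beta$ is supported away from $Z_l$. So $M_{Z_l}=1$ and $M_{Y_{l-1}}=1+C$, with $C$ as in \eqref{eq:locality}. The left side of \eqref{eq:recon} is then $1+\varphi^*C\varphi_*$, which is its own negative factor. Hence $\Theta=\Theta_l^\circ$ and $\tilde\tau=\varphi^*\beta$ on the whole locus. Consequently \eqref{eq:recon} remains true when the matrices $M$ are normalized to be $1$ along this locus.

With this normalization, their coefficients at each order in $t$ and the transverse coordinates are polynomial in $\beta$, the $q_k^{\pm1}$ and $z^{-1}$. To see this, fix a curve class $d$ on $X$. The space $\overline M_{0,s}(X,d)$ has dimension $s+O(1)$. So on it a product of $s$ insertions of degree at least four vanishes for $s\gg0$. The classes $\beta$ and $\tau_l^\circ$ have degree at least four and are pulled back from $X$. Hence invariants of $Y_{l-1}$ or $Y_l$ in classes over $d$ contain boundedly many of them. The dimension axiom then leaves finitely many curve classes, and the claim follows from \eqref{eq:M}.

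By \eqref{eq:recon}, the coefficients of $\Theta$ and $\tilde\tau$ are also polynomial in $\beta$ and the $q_k^{\pm1}$. We may therefore substitute $q_1=\dots=q_l=q$ and $\beta=\sum_{k>l}\tau_k^\circ$, and (a) persists. Property (b) persists too. Indeed, $\Theta|_{z=0}$ intertwines the quantum multiplications, so a tangent vector to the $(\tau,\varsigma)$-space killed by $d\tilde\tau$ acts by zero and thus vanishes.

The base points of consecutive steps now match. Composing the steps for $l=m,\dots,1$ gives (a)--(c) for $Z$, with $\tau^\circ=\sum_l\tau_l^\circ$. \qed

\end{document}
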